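\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GGm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rd}{\RR^d}
\newcommand{\SC}{\mathscr{C}}
\newcommand{\SO}{\mathscr{O}}
\newcommand{\SP}{\mathscr{P}}
\newcommand{\ST}{\mathscr{T}}
\newcommand{\dlog}{\operatorname{dlog}}
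\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title[Recognizing Non-archimedean and Adelic Amoebas]
  {Recognizing Non-archimedean\\ and Adelic Amoebas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{amoeba, tropical variety, adelic amoeba, local-global principle, realizability, Hilbert's tenth problem}

\subjclass[2020]{Primary: 14T20, 14T10; Secondary: 11G30, 11U05}

\begin{abstract}
Einsiedler, Kapranov, and Lind showed that the non-archimedean amoeba of an irreducible variety is a connected rational polyhedral set of pure dimension. We study how far this description can be sharpened to a characterization. For curves we obtain one at all finite places of a number field at once: connected balanced graphs, which share a spanning recession fan and almost all equal it, are always the $p$-adic amoebas of a single geometrically irreducible curve. In every dimension at least two we show that no effective characterization exists. Over a field of residue characteristic zero, it is undecidable whether a rational fan is the amoeba of an irreducible variety.
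\end{abstract}

\maketitle

\section{Amoebas}

\subsection{Generalities}\label{subsec:generalities}

Let $\kk$ be a field that is complete for a nontrivial valuation $v$, and let $X\subset\GGm^d$ be a closed subvariety over $\kk$. Write $\val$ for the map that applies $v$ to each coordinate. The \textit{tropical variety} $\ST(X)$ is the closure of $\val(X(\overline\kk))$ in $\rd$. The \textit{amoeba} of $X$ is $-\ST(X)$. The sign plays no role here, so we state all results for $\ST(X)$.

We also use the trivial valuation. If $X$ is irreducible over an algebraically closed field $k$, put
\[
   \ST_0(X)=\bigl\{(w(x_1),\dots,w(x_d)) : w \text{ a real valuation of $k(X)$ trivial on $k$}\bigr\}.
\]
The following facts can be found in \cite{BG} and \cite[Ch.~3]{MS}. The set $\ST_0(X)$ is a rational fan of dimension $\dim X$. Its formation commutes with extension of $k$ and with taking closures of images under monomial maps. If $k$ carries a valuation, then $\ST_0(X)$ is the recession fan of $\ST(X)$, and the two are equal when $X$ is defined over a trivially valued subfield.

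\subsection{Global fields}

Let $\FF$ be a number field or the function field of a curve over a finite field. In the first case $\SP$ denotes the set of all finite places. In the second it denotes the set of all places but one, chosen arbitrarily. We normalize the valuation of each completion $\FF_p$, $p\in\SP$, to have value group $\ZZ$. A variety $X\subset\GGm^d$ over $\FF$ then has a tropical variety $\ST_p(X)$ for each $p\in\SP$. Up to sign and scale, these are the non-archimedean constituents of the adelic amoeba of \cite[\S2.3]{EKL}. Almost all of them are equal to one fan, which we call the \textit{generic tropical variety} of $X$. It is $\ST_0(X_{\overline\FF})$ if $X$ is geometrically irreducible.

\subsection{Conventions}

A \textit{tropical curve} is a $\QQ$-rational polyhedral set $P\subset\rd$ of pure dimension one with balanced positive integer weights on its edges. This means that if $\bw_e$ is the weight of $e$ times its primitive outgoing direction, then $\sum_e\bw_e=\mathbf 0$ at every vertex. The \textit{recession fan} of $P$ is the tropical curve obtained by moving all unbounded edges to the origin and adding the weights of those that coincide. We write $\lambda P$ for the dilate of $P$ by $\lambda>0$. A weighted graph \textit{has shape $P$} if it equals $P$ as a set and its weights are a constant multiple of those of $P$.

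For an algebraic curve $X$, the weights on $\ST(X)$ are the usual multiplicities of the reduced curve over the algebraic closure. Fans of dimension greater than one are regarded simply as sets.

\section{Main results and examples}

\subsection{The structure theorem and the recognition problem}

Our starting point is the main result of \cite[\S2.2]{EKL}, which builds on work of Bieri and Groves \cite{BG}.

\begin{theorem}[Einsiedler--Kapranov--Lind]\label{thm:EKL}
Let $X\subset\GGm^d$ be irreducible of dimension $r$. Then $\ST(X)$ equals the Bieri--Groves set of $X$. It is a connected polyhedral set of pure dimension $r$, rational over the value group of $\overline\kk$.
\end{theorem}

Einsiedler and Lind asked which further conditions make such a set the amoeba of a prime ideal \cite{AIM}. Several necessary conditions are now known. The set $\ST(X)$ is balanced \cite[\S3.3]{MS} and connected through codimension one \cite{CP}. It has a higher connectivity in the sense of graph theory \cite{MY,GHM}. The Hodge index theorem \cite{BH} and algebraic matroids \cite{Yu} give more restrictions. We show that for curves over global fields the list is complete, even for all places of $\SP$ together. We also show that from dimension two on, no checkable list can be complete.

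\subsection{Adelic amoebas of curves}

\begin{theorem}\label{thm:curves}
Let $(P_p)_{p\in\SP}$ be a family of subsets of $\rd$. The following are equivalent.

\textnormal{(a)} There is a geometrically irreducible curve $X\subset\GGm^d$ defined over $\FF$, not contained in a translate of a proper subtorus, such that $\ST_p(X)=P_p$ for every $p\in\SP$.

\textnormal{(b)} The $P_p$ admit weights that make them connected tropical curves with a common recession fan $\Sigma$, where $\Sigma$ spans $\rd$ and $P_p=\Sigma$ for almost all $p$.

Moreover, given any weights as in \textnormal{(b)}, one can choose $X$ so that the multiplicities of all the $\ST_p(X)$ are these weights times a single constant.
\end{theorem}

\begin{remark}
The implication (a)$\Rightarrow$(b) is known. It consists of Theorem \ref{thm:EKL}, the balancing condition, and the fact that the weighted recession fan is read off from the orders of the coordinates at the punctures of $X$. We prove the converse in Section \ref{sec:curves}.

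Earlier lifting theorems for tropical curves concern a single valuation and control the genus and the weights. They apply to plane curves \cite{Mi}, to curves of genus zero or one \cite{NS,Sp,CK}, and to non-superabundant curves under further hypotheses \cite{CFPU}. In that setting there are real obstructions \cite{Mi,Sp,Ka}. Theorem \ref{thm:curves} has no hypothesis on genus, valence, or superabundance. In exchange, we give no bound on the genus of $X$ or on the constant.
\end{remark}

\begin{example}
Let $P$ and $P'$ be any two connected tropical space curves of degree $m$. Thus each has total weight $m$ at infinity in each of the directions $\mathbf e_1,\mathbf e_2,\mathbf e_3,-\mathbf e_1-\mathbf e_2-\mathbf e_3$, and no other unbounded edges. Neither need lift to a curve of degree $m$. Nevertheless some geometrically irreducible curve over $\QQ$ has $\ST_2(X)=P$ and $\ST_3(X)=P'$, while $\ST_p(X)$ is the standard tropical line for every $p\ge5$.
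\end{example}

\begin{remark}
A place has to be left out. Over a function field, prescribe the standard tropical line in $\RR^2$ at all places but one, and a nontrivial translate of it at the remaining place. An equation of $X$ would have a triangle as its Newton polygon. The ratio of some two of its vertex coefficients would have nonzero valuation at exactly one place, contrary to the product formula.
\end{remark}

\subsection{Amoebas of higher dimension}

\begin{theorem}\label{thm:undecidable}
There is a constant $d_0$ with the following property. Fix $r\ge2$ and $d\ge r+d_0$. Given a rational fan $P\subset\rd$ of dimension $r$, neither of the following questions is algorithmically decidable.

\textnormal{(a)} Is $P=\ST(X)$ for an irreducible variety $X$ over $\kk$? Here $\kk$ is any fixed complete field of residue characteristic zero.

\textnormal{(b)} Is $P$ the generic tropical variety of an irreducible variety over $\QQ$?
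\end{theorem}

The proof is in Section \ref{sec:undecidable}. An immediate consequence limits all possible refinements of Theorem \ref{thm:EKL}.

\begin{corollary}
Let $r$, $d$, and $\kk$ be as above. Consider any decidable property of rational fans that holds for all those of the form $\ST(X)$, with $X\subset\GGm^d$ irreducible of dimension $r$. Then infinitely many $r$-dimensional fans in $\rd$ have this property without being of that form.
\end{corollary}

\begin{remark}
It is essential that multiplicities are not prescribed, as in the question of Einsiedler and Lind. Multiplicities bound the degree, and the realizations are then parametrized by a space of finite type, although it can be arbitrarily singular \cite{KP}. Yu \cite{Yu} found balanced fans that are not realizable with any multiplicities. Theorem \ref{thm:undecidable} leaves open the case of small codimension and that of a fixed field of positive residue characteristic.
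\end{remark}

\section{Potential theory and the proof for curves}\label{sec:curves}

Fix weighted $P_p$ and $\Sigma$ as in Theorem \ref{thm:curves}(b). Let $\bw_1,\dots,\bw_n\in\ZZ^d$ be the weighted direction vectors of $\Sigma$, so that $\sum\bw_i=\mathbf 0$. Sections $s_1,\dots,s_n$ of one line bundle on a curve define a rational map $\prod s_i^{\bw_i}$ to $\GGm^d$. We first choose the curve and then the sections.

\subsection{Reminder on potentials}

References for this subsection are \cite{Th,BPR1,BPR2}. Let $C$ be a smooth connected projective curve over the completion of $\overline\FF_p$, and let $C^{\an}$ be its Berkovich space. A $\QQ$-divisor $D$ of degree zero has a \textit{potential} $g_D\colon C^{\an}\smallsetminus|D|\to\RR$. It is characterized up to an additive constant as follows. It factors through the retraction onto a skeleton of $(C,|D|)$, it is affine on edges, its slope along the ray leading to a point $Q$ is the coefficient of $Q$ in $D$, and its outgoing slopes at each vertex add up to zero. We have $g_{\dv f}=v(f)$, and $g_{\varphi^*D}=g_D\circ\varphi$ for finite morphisms $\varphi$.

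A \textit{system} on $C$ is a tuple $E=(E_1,\dots,E_n)$ of effective $\QQ$-divisors with disjoint supports and a common positive degree. Let $\ST(E)\subset\rd$ be the image of the vector-valued potential of $\sum\bw_iE_i$. It is defined up to translation. We weight each edge by the sum of the lattice lengths of the slopes along the edges of the skeleton that cover it. Then $\ST(\lambda E)$ has shape $\lambda\ST(E)$, and $\ST(\varphi^*E)$ has shape $\ST(E)$.

If $E_i=\dv s_i$ for sections of one line bundle, we use $\val\circ\prod s_i^{\bw_i}$ as the potential. In this case $\ST(E)$ has the shape of the tropical variety of the image curve \cite{ST,BPR2}.

\begin{lemma}\label{lem:discs}
\textnormal{(a)} Take finitely many disjoint open discs in $C^{\an}$, each labelled by an index $i$. Let $E$ and $E'$ be systems such that $E_i$ and $E_i'$ are supported in the discs labelled $i$ and have the same degree in each. Then their potentials can be chosen to agree outside the discs, and with this choice $\ST(E)=\ST(E')$.

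\textnormal{(b)} If $C$ has a smooth model on which the $E_i$ have disjoint reductions, then $\ST(E)$ has shape $\Sigma$ when the potential is normalized to vanish at the point of $C^{\an}$ given by the special fiber.
\end{lemma}

\begin{proof}
(a) Identify each disc with $\{|z|<1\}$. The function that equals $\sum_Q(E_i-E_i')(Q)\,v(z-z(Q))$ on each disc, the sum being over its points, and vanishes elsewhere is a potential of $E_i-E_i'$. This proves the first claim. On a disc labelled $i$, the potential of $\sum\bw_jE_j$ is its boundary value plus $\bw_i\sum_QE_i(Q)\,v(z-z(Q))$. Its image is a ray in the direction $\bw_i$, with a weight that depends only on the degree of $E_i$ in the disc.

(b) Apply the last observation to the residue discs, which have a common boundary point.
\end{proof}

\subsection{Choosing the curve}

\begin{proposition}\label{prop:curve}
There are a smooth geometrically connected projective curve $C$ over $\FF$ and a rational $\lambda_0>0$ with the following property. For every $p\in\SP$ there is a system $E_p$ of degree one on $C$, defined over $\FF_p$, such that $\ST(E_p)$ has shape $\lambda_0P_p$ up to translation.
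\end{proposition}

\begin{proof}
Let $S_0\subset\SP$ be a finite nonempty set outside which $P_p=\Sigma$. For $p\in S_0$ regard $P_p$ as a graph with at least one vertex. Define the length $\ell_e$ of a bounded edge by requiring that its endpoints differ by $\ell_e\bw_e$. Choose an integer $\Lambda>0$ such that all the $\Lambda\ell_e$, for all $p\in S_0$, are integers.

Fix $p\in S_0$. Over the residue field there are smooth geometrically connected projective curves of genus at least two with arbitrarily many rational points. Gluing such curves at rational points gives a stable curve with dual graph $P_p$, with a marked rational point for each unbounded edge. The moduli stack of stable marked curves is smooth over $\ZZ$, and the smoothing parameters of the nodes form part of a system of \'etale coordinates \cite{Kn}. Hence our curve lifts to the henselization of the local ring at $p$ in such a way that the node $e$ has thickness $\Lambda\ell_e$. The generic fiber $C_p$ and its marked points $Q_e$ are defined over a finite separable extension $\FF'\subset\FF_p$ of $\FF$.

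For each unbounded edge $e$ in the direction $\bw_i$, write $\bw_e=\mu_e\bw_i$, and put $E_{p,i}^0=\sum\mu_eQ_e$. This divisor has degree one, since $\Sigma$ is the recession fan of $P_p$. The skeleton of the marked curve $C_p$ is the graph $P_p$ with lengths $\Lambda\ell_e$. By the balancing condition, the obvious map from it onto $\Lambda P_p$ is a potential of $\sum\bw_iE_{p,i}^0$. So $\ST(E_p^0)$ has shape $\Lambda P_p$.

Let $V_p$ be the Weil restriction of $C_p$ from $\FF'$ to $\FF$. It is geometrically a product of curves, and over $\FF_p$ it projects onto $C_p$. Choose a very ample line bundle $L_p$ on $V_p$. By Bertini's theorem, $V=\prod_{p\in S_0}V_p$ contains a smooth geometrically connected curve $C$ over $\FF$ that is a complete intersection of sections of $\boxtimes_p L_p^{a_p}$, for any given integers $a_p>0$. Expanding the intersection number with a fiber shows that the projection $C_{\FF_p}\to(C_p)_{\FF_p}$ has degree
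\[
   \frac{\kappa_p}{a_p}\prod_{q\in S_0}a_q^{\dim V_q},
\]
where $\kappa_p$ is a positive integer independent of the $a_q$. Taking $a_p=\kappa_p$ makes all these degrees equal to one number $\delta$. For $p\in S_0$ let $E_p$ be $1/\delta$ times the pullback of $E_p^0$, and put $\lambda_0=\Lambda/\delta$.

For $p\notin S_0$, take $n$ closed points of $\PP^1_{\FF_p}$ with disjoint reductions. Pull them back under a finite map $C\to\PP^1$ and scale them to have degree one. By Lemma \ref{lem:discs}(b) the resulting system gives the shape $\Sigma=\lambda_0P_p$.
\end{proof}

\subsection{Local and global sections}

The next two lemmas follow the method that Moret-Bailly \cite{MB} used for Rumely's local-global principle \cite{Ru}. We include proofs because we need to know how many zeros fall in each disc.

Choose a finite nonempty $S\subset\SP$, containing all $p$ with $P_p\ne\Sigma$, as follows. If $R$ is the ring of elements of $\FF$ that are integral at all $p\in\SP\smallsetminus S$, then $C$ should extend to a smooth projective curve $\SC$ over $R$ with geometrically connected fibers. Let $H$ be an ample line bundle on $\SC$.

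\begin{lemma}\label{lem:local}
Let $p\in S$ and let $E$ be an effective $\QQ$-divisor of degree one on $C_{\FF_p}$. Surround its geometric points by disjoint open discs. For all sufficiently divisible $m$, the bundle $H^m$ has a section over $\FF_p$ whose divisor has the same degree in each disc as $(m\deg H)E$.
\end{lemma}

\begin{proof}
Let $g$ be the genus of $C$. Choose a positive integer $e>2g-2$ such that $eE$ is integral. The divisors with the same degree in each disc as $eE$ form an open set $U\subset(\Sym^eC)(\FF_p)$. The map $\Sym^eC\to\Pic^eC$ is smooth, so the classes of $E'-eE$ with $E'\in U$ fill a neighborhood of zero in $(\Pic^0C)(\FF_p)$. This group is profinite. Hence the neighborhood contains the class of $mH-(m\deg H)E$ once $m$ is sufficiently divisible. For the corresponding $E'$, the effective divisor $E'+(m\deg H-e)E$ is the divisor of a section of $H^m$.
\end{proof}

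\begin{lemma}\label{lem:global}
Let $Z\subset\SC$ be a nonempty closed subscheme, finite and flat over $R$, with \'etale generic fiber. For each $p\in S$ let $\sigma_p$ be a section of $H$ over $\FF_p$ with no zeros on $Z$, and let $U_p$ be a finite union of open discs containing its zeros. Then there are arbitrarily large $m$ and sections $s\in\Gamma(\SC,H^m)$ such that $s$ is invertible along $Z$, its divisor on $C$ is \'etale, and
\begin{equation}\label{eqn:close}
   |s/\sigma_p^m-1|_p<1\quad\text{outside $U_p$, for all $p\in S$.}
\end{equation}
\end{lemma}

\begin{proof}
The ring $A=\SO(Z)$ is an $R$-order in a product of global fields, so $\Pic A$ is finite. Replace $H$ and the $\sigma_p$ by a power. We may then assume that $H|_Z$ has a generator $\theta$, and that for all $m\ge1$ the bundle $H^m(-Z)$ has no first cohomology on $\SC$ and is very ample on $C$.

Put $\alpha=(\sigma_p/\theta)_p\in\prod_{p\in S}(A\otimes_R\FF_p)^\times$. By finiteness of class groups, a power of $\alpha$ has the same valuations at the places over $S$ as some unit of the normalization of $A$. Here we use that $\SP$ omits a place. A power of that unit lies in $A^\times$. Since local unit groups are profinite, there are arbitrarily large $m$ and units $\epsilon\in A^\times$ with $\epsilon\alpha^{-m}$ as close to $1$ as we please.

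Restriction of sections of $H$ to $Z$ is surjective. So we may choose $m$, $\epsilon$, and sections $\tau_p$ of $H$ over $\FF_p$ such that $\tau_p|_Z=\epsilon\alpha^{-m}\sigma_p|_Z$ and $|\tau_p/\sigma_p-1|_p<1$ on the compact complement of $U_p$. Then $\sigma_p^{m-1}\tau_p$ satisfies the inequality in \eqref{eqn:close}, and it restricts to $\epsilon\theta^m$ on $Z$.

The sections of $H^m$ on $\SC$ that restrict to $\epsilon\theta^m$ form a coset of $\Gamma(\SC,H^m(-Z))$. Since $R$ is dense in $\prod_{p\in S}\FF_p$, this coset is dense in the product of the corresponding affine spaces over the $\FF_p$. In that product, \eqref{eqn:close} defines a nonempty open set. Having an \'etale divisor is a nonempty Zariski open condition, by Bertini's theorem, since $H^m(-Z)$ is very ample. Hence some member of the coset has both properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}

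For $p\in S$, surround the points of the system $E_p$ by disjoint discs, labelled by the index of the divisor. Apply Lemma \ref{lem:local} with a common exponent, and replace $H$ by that power. We get sections $\sigma_{1,p},\dots,\sigma_{n,p}$ of $H$ over $\FF_p$. By Lemma \ref{lem:discs}(a), the map $\prod_i\sigma_{i,p}^{\bw_i}$ has a tropical image of shape $\lambda P_p+\mathbf c_p$. Here $\lambda=\lambda_0\deg H$ does not depend on $p$, and $\mathbf c_p\in\QQ^d$.

The lattice $W=\sum\ZZ\bw_i$ has rank $d$. After passing to another power we may assume that $\lambda\in\ZZ$ and $\mathbf c_p\in W$. Multiplying the $\sigma_{i,p}$ by powers of a uniformizer then gives $\mathbf c_p=\mathbf 0$.

Let $Z_0\subset\SC$ be the closure of a separable closed point of $C$ at which no $\sigma_{i,p}$ vanishes. We run through $i=1,\dots,n$ twice. At each step we apply Lemma \ref{lem:global} to the sections $\sigma_{i,p}$ and the discs labelled $i$. For $Z$ we take the reduced union of $Z_0$ and the zero sets of all sections constructed so far with an index other than $i$. This is allowed, since by \eqref{eqn:close} those zeros lie in discs with other labels. No section so constructed vanishes on a whole fiber of $\SC$, because it is invertible along $Z_0$. Its zero scheme is therefore finite and flat over $R$.

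After the first round, take powers to obtain sections $s_i'$ of a common bundle $H^{m_1}$. In the second round use $H^{m_1}$ and $\sigma_{i,p}^{m_1}$ to obtain sections $s_i''$ of $H^{m_1k_i}$ with $k_i\ge2$. Put
\[
   k=\max_ik_i,\qquad m=m_1k,\qquad s_i=s_i''\,(s_i')^{k-k_i}\in\Gamma(\SC,H^m).
\]
The zero sets of the $s_i$ on $\SC$ are pairwise disjoint. Each $s_i$ satisfies \eqref{eqn:close} with respect to $\sigma_{i,p}$. Each also has a simple zero on $C_{\overline\FF}$, since $s_i''$ has only simple zeros and has more zeros than $s_i'$.

Let $u=\prod s_i^{\bw_i}$ and $N=m\lambda$. If $p\in S$, then \eqref{eqn:close} shows that $s_i$ and $\sigma_{i,p}^m$ have equally many zeros in each disc, and that their ratio has absolute value one outside the discs. By Lemma \ref{lem:discs}(a), the tropical image of $u$ has shape $NP_p$. If $p\in\SP\smallsetminus S$, it has shape $\Sigma=NP_p$ by Lemma \ref{lem:discs}(b).

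It remains to remove the dilation by $N$. View $u$ as a map from the punctured curve to the split torus $T$ with cocharacter lattice $W$. Let $C'$ be the pullback along $u$ of the $N$th power map of $T$. We claim that $C'$ is geometrically irreducible. The inseparable part of the power map is a universal homeomorphism, so it is enough to consider the largest divisor $N'$ of $N$ that is invertible in $\FF$. Suppose that $\chi$ is a character of $T$ and that $\chi(u)$ is an $N'$th power in $\overline\FF(C)$. The simple zeros of the $s_i$ show that $N'$ divides every $\langle\chi,\bw_i\rangle$. Thus $\chi$ is divisible by $N'$, and Kummer theory gives the claim.

Let $X$ be the image of $C'$ under its projection to $T$, followed by the isogeny $T\to\GGm^d$. This is a geometrically irreducible curve over $\FF$, and $\ST_p(X)$ has shape $P_p$ for every $p\in\SP$. Comparing recession fans shows that the constant of proportionality does not depend on $p$. Since $\Sigma$ spans $\rd$, the curve lies in no translate of a proper subtorus. \qed

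\section{Configurations of functions and undecidability}\label{sec:undecidable}

In this section $k$ is algebraically closed of characteristic zero. We attach a surface to a finite set of functions on a curve, and show that every surface with a fan of this kind yields such a set of functions. We then express Diophantine equations through orders of vanishing. The main point is to do this with orders that are bounded independently of the size of the solution.

\subsection{The surface of a configuration}

Let $L$ be the function field of a smooth projective curve over $k$. A \textit{configuration} is a tuple of distinct elements $a_1,\dots,a_m\in L$ such that $a_3=0$, $a_4=1$, and $(a_j-a_1)/(a_2-a_1)$ is nonconstant for all $j\ge3$. Each point $Q$ of the curve has an \textit{order vector} $(\ord_Q(a_i-a_j))_{1\le i<j\le m}$.

Let $O$ be a finite set of integer vectors $\bo=(o_{ij})_{1\le i<j\le m}$ that contains $\mathbf 0$. We put $o_{ji}=o_{ij}$. Call $O$ \textit{admissible} if the following hold:
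\begin{enumerate}
\item[(A1)] for $\bo\in O$ and distinct $i,j,l$, the minimum of $o_{ij},o_{jl},o_{il}$ is attained at least twice;
\item[(A2)] $o_{34}=0$ for all $\bo\in O$;
\item[(A3)] for each $j\ge3$, the functions $o_{1j}-o_{12}$ and $o_{2j}-o_{12}$ on $O$ are linearly independent.
\end{enumerate}
A configuration \textit{has type $O$} if its order vectors and the elements of $O$ span the same rays. Then $O$ is admissible. Indeed, (A3) holds because $\xi$ and $1-\xi$ are multiplicatively independent modulo constants for nonconstant $\xi$.

Define $P[O]$ to be the set of all $(u_{ij})_{0\le i<j\le m}$ for which there are $\bo\in O$, $s\ge0$, $\rho\in\RR$, and $l\ge1$ with
\[
   u_{ij}=s\,o_{ij}\ \ (i\ge1),\qquad u_{0l}=\rho,\qquad u_{0j}=\min\{\rho,s\,o_{lj}\}\ \ (j\ne l).
\]
For admissible $O$ this is a two-dimensional rational fan, computable from $O$.

\begin{proposition}\label{prop:rigid}
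Let $O$ be admissible. Then $P[O]=\ST_0(X)$ for an irreducible surface $X$ over $k$ if and only if there is a configuration of type $O$ over $k$.
\end{proposition}

The proof recovers addition from multiplication and algebraic dependence. This idea underlies the reconstruction of function fields by Bogomolov and Tschinkel \cite{BT}. In characteristic zero the case we need is a short computation.

\begin{lemma}\label{lem:four}
Let $x_1,x_2,y_1,y_2,z$ be nonzero rational functions on an irreducible surface, with $x_1$ and $y_1$ algebraically independent. Assume that each of the pairs $(x_1,x_2)$ and $(y_1,y_2)$ is algebraically dependent but multiplicatively independent modulo constants. Assume also that $z/y_i$ is algebraic over $k(x_i/y_i)$ for $i=1,2$. Then there are $c\in\QQ^\times$, $\xi\in k(x_1,x_2)$, and $\eta\in k(y_1,y_2)$ such that
\[
   c\,\dlog\,(x_1,\,x_2,\,y_1,\,y_2,\,z)=\dlog\,(\xi,\,\xi-1,\,\eta,\,\eta-1,\,\xi-\eta).
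\]
Both $\eta$ and $c$ are determined by $(y_1,y_2)$.
\end{lemma}

\begin{proof}
We may assume $k=\CC$ and work near a general point. Let $V_i$ be the vector field with $V_ix_i=x_i$ and $V_iy_i=y_i$. It kills $x_i/y_i$, hence also $z/y_i$, and so $V_iz=z$.

In the coordinates $(x_1,y_1)$, each $V_i$ is the sum of a vector field in $x_1$ alone and one in $y_1$ alone. Both components of $V_1-V_2$ are nonzero, because $x_1/x_2$ and $y_1/y_2$ are nonconstant. Choose local coordinates $s=s(x_1)$ and $t=t(y_1)$ with $V_1-V_2=\partial_s+\partial_t$. Then $z=h(s-t)$ for some function $h$. Writing $V_1=\xi(s)\partial_s+\eta(t)\partial_t$, we get
\[
   \bigl(\xi(s)-\eta(t)\bigr)h'(s-t)=h(s-t).
\]
Thus $\xi(s)-\eta(t)$ depends only on $s-t$. So $\xi'$ and $\eta'$ are equal to one constant $c$. We also have
\[
   \dlog\,(x_1,x_2,y_1,y_2,z)=\Bigl(\frac{ds}{\xi},\ \frac{ds}{\xi-1},\ \frac{dt}{\eta},\ \frac{dt}{\eta-1},\ \frac{ds-dt}{\xi-\eta}\Bigr).
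\]
If $c=0$, then $\dlog x_1$ and $\dlog x_2$ have a constant ratio. It is rational, as one sees from residues, and this contradicts multiplicative independence. So $c\ne0$, and the asserted identity follows. The formula $\xi/(\xi-1)=\dlog x_2/\dlog x_1$ and its analogue for $\eta$ show that $\xi$ and $\eta$ lie in the stated fields. They also show that $(y_1,y_2)$ determines $\eta$, and hence $c$. Residues show that $c$ is rational.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Given a configuration of type $O$, adjoin a variable $a_0$ to $L$. Let $X$ be the surface parametrized by the differences $a_i-a_j$, $0\le i<j\le m$. A valuation $w$ of $L(a_0)$ that is trivial on $k$ restricts on $L$ to a nonnegative multiple of some $\ord_Q$. If $l\ge1$ maximizes $\rho=w(a_0-a_l)$, then $w(a_0-a_j)=\min\{\rho,w(a_l-a_j)\}$. Every pair $(l,\rho)$ is attained by a Gauss valuation. Hence $\ST_0(X)=P[O]$.

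Conversely, suppose that $\ST_0(X)=P[O]$, and let $z_{ij}$ be the coordinate functions on $X$. By \S\ref{subsec:generalities}, the transcendence degree of a set of monomials is the dimension of the corresponding linear image of $P[O]$. In particular, the $z_{ij}$ with $i\ge1$ generate a field of transcendence degree one. Let $L$ be its algebraic closure in $k(X)$. Property (A1) holds on $P[O]$ also for triples that include the index $0$. So for any three indices, the ratios of the three corresponding coordinates are algebraically dependent.

Fix $j\ge3$ and put
\[
   (x_1,x_2,y_1,y_2,z)=(z_{1j},z_{2j},z_{01},z_{02},z_{0j})/z_{12}.
\]
The functions $x_1,x_2\in L$ are multiplicatively independent modulo constants by (A3). So are $y_1,y_2$, because $P[O]$ contains all the basis vectors $\mathbf e_{0l}$. Moreover $y_1\notin L$, since $u_{01}$ takes every real value over each $s\bo$. The triples $(0,1,2)$, $(0,1,j)$, and $(0,2,j)$ give the remaining hypotheses of Lemma \ref{lem:four}. We obtain a nonconstant $\xi_j\in L$, together with $c$ and $\eta\notin L$ that do not depend on $j$. A valuation with value vector $\mathbf e_{01}$ has $w(\eta)=c$ and $w(\eta-1)=0$, so $c>0$.

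Put $\xi_1=0$ and $\xi_2=1$, and work in an algebraic closure of $k(X)$. For all $j\ge1$, the function $(z_{0j}/z_{12})^c$ is a constant times $\eta-\xi_j$. The $\xi_j$ are distinct, since $z_{0i}/z_{0j}$ is nonconstant for $i\ne j$. For $1\le i<j$ let $\zeta=(z_{ij}/z_{12})^c$. The triple $(0,i,j)$ shows that $(\eta-\xi_i)/\zeta$ and $(\eta-\xi_j)/\zeta$ are algebraically dependent. Their ratio is transcendental over $L$, while their difference $(\xi_j-\xi_i)/\zeta$ is algebraic over $L$. So this difference is constant.

Finally put $a_j=(\xi_j-\xi_3)/(\xi_4-\xi_3)$. By (A2) the function $z_{34}$ is constant. Hence $a_i-a_j$ is a constant times $z_{ij}^c$. The projection of $P[O]$ to the coordinates with $i\ge1$ is the union of the rays through $O$. Therefore $(a_j)$ is a configuration of type $O$.
\end{proof}

\subsection{Arithmetic by orders of vanishing}\label{subsec:arithmetic}

Consider a finite list of elements of $L$ that includes $0$, $1$, and a nonconstant $x$. Repetitions are allowed, and $\ord 0=\infty$. An \textit{order condition} requires that a given Boolean combination of homogeneous linear inequalities, among the orders of the differences of these elements, holds at every point of the curve.

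For differences $f\ne0$ and $g$, the statement that $g/f$ is constant is the order condition $\ord g\ge\ord f$. As in von Staudt's construction, this lets us add and multiply constants $\alpha,\beta,\gamma$ with the help of auxiliary elements $a$:
\begin{itemize}
\item $a=x+\alpha$ exactly when $a-x$ and $(a-\alpha)/x$ are constant. In that case $\gamma=\alpha+\beta$ exactly when $(a-\gamma)/(x-\beta)$ is constant.
\item $a=\alpha x$ exactly when $a/x$ and $(a-\alpha)/(x-1)$ are constant. In that case $\gamma=\alpha\beta$ exactly when $(a-\gamma)/(x-\beta)$ is constant.
\item $a=1+\alpha(x-1)$ exactly when $a-\alpha x$ and $(a-1)/(x-1)$ are constant.
\end{itemize}
So any polynomial equation over $\ZZ$ among constants can be expressed by order conditions.

To single out the integers, we recover an exponent from a derivative at $x=1$, as in Denef's work on polynomial rings \cite{De}. For constants $q,\xi,\eta$ and a function $f$, consider the order conditions
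\begin{enumerate}
\item[(E1)] if $\ord x=0$, then $\ord f=0$;
\item[(E2)] if $\ord(x-1)>0$, then $\ord\bigl(f-1-q(x-1)\bigr)\ge2\ord(x-1)$;
\item[(E3)] if $\ord(x-\xi)>0$, then $\ord(f-\eta)>0$.
\end{enumerate}

\begin{lemma}\label{lem:norm}
Let $N=[L:k(x)]$. Conditions \textnormal{(E1)} and \textnormal{(E2)} imply $Nq\in\ZZ$. If also $\xi\ne0$ and \textnormal{(E3)} holds, then $\eta^N=\xi^{Nq}$.
\end{lemma}

\begin{proof}
By (E1), the norm of $f$ to $k(x)$ has the form $cx^M$. By (E2), it is congruent to $(1+q(x-1))^N$ modulo $(x-1)^2$. Thus $c=1$ and $M=Nq$. By (E3), its value at $\xi$ is $\eta^N$.
\end{proof}

\subsection{Solutions with bounded orders}

Say that a finite subset of $L$ is \textit{$H$-bounded} if each of its order vectors is a positive multiple of an integer vector with entries in $[-H,H]$. The orders of $x^q$ would reveal $q$. The next lemma provides a substitute for $x^q$ whose orders do not.

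\begin{lemma}\label{lem:bounded}
Let $q\in\QQ\cap[-1,1]$, $\xi\in k\smallsetminus\{0,1\}$, and $\eta\in k$. Suppose that $\eta^{N_0}=\xi^{N_0q}$ for some $N_0\ge1$ with $N_0q\in\ZZ$. Let $\ell$ be the polynomial of degree at most two with $\ell(1)=1$, $\ell'(1)=q$, and $\ell(\xi)=\eta$. Let $A\subset L$ be an $H$-bounded set containing $0,1,\xi,x,\ell(x)$, where $H\ge1$ is an integer, and put $B=H+4$.

Then a finite extension of $L$ contains a function $f$ satisfying \textnormal{(E1)--(E3)} such that $A\cup\{f\}$ is $BH$-bounded. Moreover $\ord f=\pm B\ord x$ wherever $\ord x\ne0$.
\end{lemma}

\begin{proof}
Put $R=k[x^{\pm1}]$, $h=(x-1)^2(x-\xi)$, and $N=2BN_0$. Then $h$ and $\ell$ are coprime, and $x^{Nq}\equiv\ell^N\pmod h$. Let $M_n\subset R[T]$ be the $R$-span of the polynomials $(T-\ell)^{n-j}h^j$, $0\le j\le n$. It consists of the elements of degree at most $n$ in the ideal $(T-\ell,h)^n$.

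\textit{Step 1: a polynomial with prescribed Newton polygon.} Let $\Pi\subset\RR^2$ be the parallelogram with opposite vertices $(0,Nq)$ and $(N,0)$ and sides of slopes $\pm B$. We construct
\[
   F=\sum_{j=0}^Nc_j(x)T^j\in M_N,\qquad c_N=1,\quad c_0=x^{Nq},
\]
such that $(j,i)\in\Pi$ for every monomial $x^iT^j$ of $F$.

For $n\ge2$, the $R$-linear combinations of $h(T-\ell)^{n-1}$ and $h^n$ have degree less than $n$. By coprimality, their constant terms run through all of $hR$. Adding one of them to $(T-\ell)^N$ gives an $F\in M_N$ with the required $c_N$ and $c_0$. In the same way, the coefficients of $T^n$ and $T^0$ in an element of $M_n$ can be any two multiples of $h$.

Now $T^jh^{2j}M_{N-2j}\subset M_N$. Hence, for $j=1,2,\dots,N/2$ in turn, we may change $c_j$ and $c_{N-j}$ by arbitrary multiples of $h^{2j+1}$ without disturbing the coefficients already treated. Every class in $R/(h^{2j+1})$ has a representative supported on any given $6j+3$ consecutive exponents. The vertical slice of $\Pi$ over $j$ has integer endpoints and length
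\[
   \min\{2Bj,\ 2B(N-j),\ N(B-|q|)\}\ge2(B-1)\min\{j,N-j\}.
\]
Since $B\ge5$, there is enough room, and $F$ exists.

The other two vertices of $\Pi$ lie over the integers $j_\pm=N_0(B\pm q)$. The slices there have length $N(B-|q|)\ge3N=\deg h^N$. So there are elements $h^Nx^{i_\pm}T^{j_\pm}\in M_N$ that are supported in $\Pi$ and reach these vertices. Add to $F$ a general $k$-linear combination of these two elements. Then the Newton polygon of $F$ is exactly $\Pi$.

\textit{Step 2: the function $f$.} Since $F\in M_N$, the polynomial
\[
   G(x,Y)=h^{-N}F(x,\ell+hY)
\]
lies in $R[Y]$ and is monic. By the general choice just made, we may assume that $G$ is nonzero on any given finite set of points $(x_0,Y_0)$ with $x_0\ne0$. Indeed, if $\ell+hY$ is nonzero at such a point, then so are the two added terms after division by $h^N$. If it is zero, then $h(x_0)\ne0$ and the value of $G$ is $x_0^{Nq}h(x_0)^{-N}$.

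We use the following finite set. For each of the finitely many points $Q$ at which $A$ has a nonzero order vector and $\ord_Qx=0$, we take the pairs $(x(Q),Y_0)$, where $Y_0$ runs over the finite values at $Q$ of the functions $(a-\ell)/h$, $a\in A$.

Let $f$ be a root of $F$, and put $g=(f-\ell)/h$. Then $f$, $1/f$, and $g$ are integral over $R$. This gives (E1)--(E3). The Newton polygon gives $\ord f=\pm B\ord x$ wherever $\ord x\ne0$.

\textit{Step 3: the order vectors.} Consider a point of the curve with function field $L(f)$. Suppose first that the order vector of $A$ is zero there. Then the elements of $A$ have distinct finite values, and $f$ is finite. So at most one $f-a$ has nonzero order, and the new order vector is a multiple of a basis vector.

Otherwise, scale $\ord$ so that the order vector of $A$ is integral with entries in $[-H,H]$. If $\ord x\ne0$, then $H<|\ord f|\le BH$, and so $\ord(f-a)=\min\{\ord f,\ord a\}$. If $\ord x=0$, then $g$ is finite, and its value differs from that of $(a-\ell)/h$ by Step 2. Hence $\ord(f-a)=\min\{\ord h,\ord(a-\ell)\}$, an integer of absolute value at most $2H$.
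\end{proof}

\subsection{Proof of Theorem \ref{thm:undecidable}}

By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Ma}, there is a polynomial $D\in\ZZ[t,n_1,\dots,n_s]$ such that the set
\[
   K=\{\nu\ge1: D(\nu,n_1,\dots,n_s)=0\text{ has a solution in nonzero integers}\}
\]
is not recursive. (Every integer is a difference of two nonzero ones.)

For $\nu\ge1$ we form a system of order conditions. Its list of elements consists of $0,1,2,x$, constants $t,n_i,q_i,q_i',\xi_i$, functions $f_0,f_i,f_i'$ for $1\le i\le s$, and the auxiliary elements required by \S\ref{subsec:arithmetic}. It also contains elements $a_1,a_2,\ell_i,\ell_i'$ on which no condition is imposed. The conditions are:
\begin{enumerate}
\item $D(t,n_1,\dots,n_s)=0$, $\ n_iq_i=1$, $\ (1+\xi_i)q_i'=1$, and $\ord\xi_i=0$;
\item $\ord f_0=\nu\ord x$, and (E2) for $(f,q)=(f_0,t)$;
\item (E1)--(E3) for $(f,q,\xi,\eta)=(f_i,q_i,\xi_i,2)$;
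\item (E1) and (E2) for $(f,q)=(f_i',q_i')$.
\end{enumerate}
The length $m_0$ of the list does not depend on $\nu$.

Suppose that the system has a solution with $x$ nonconstant, over some $k$. By (2), $f_0$ is a constant times $x^\nu$, and then $t=\nu$. By (4) and Lemma \ref{lem:norm}, $q_i'$ is rational, and hence so is $\xi_i$. By (3) and the same lemma, $2^N=\xi_i^{Nq_i}$ with $Nq_i\in\ZZ$. So $n_i=1/q_i$ is the $2$-adic valuation of $\xi_i$, which is an integer. Thus $\nu\in K$.

Conversely, let $\nu\in K$, with a solution $(n_i)$. Take $k=\overline\QQ$ and
\[
   \xi_i=2^{n_i},\qquad f_0=x^\nu,\qquad a_1=x^{\nu+3},\qquad a_2=x^{\nu+4}.
\]
The numbers $q_i$ and $q_i'$ lie in $[-1,1]$. Let $\ell_i$ and $\ell_i'$ be the polynomials of Lemma \ref{lem:bounded} for the data $(q_i,\xi_i,2)$ and $(q_i',2,2^{q_i'})$. All elements of the list other than the $f_i$ and $f_i'$, $i\ge1$, are now polynomials in $x$ of degree at most $\nu+4$. So they form a $(\nu+4)$-bounded set. Applying Lemma \ref{lem:bounded} $2s$ times produces the $f_i$ and $f_i'$.

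The resulting solution is $H(\nu)$-bounded, where $H(\nu)$ is obtained from $\nu+4$ by iterating $H\mapsto H(H+4)$ a total of $2s$ times. This bound does not involve the $n_i$. Moreover $(a-a_1)/(a_2-a_1)$ is nonconstant for every other element $a$ of the list. For the polynomials this follows from their degrees. For the remaining functions it follows from their orders at the poles of $x$. So the distinct elements of the solution form a configuration.

We now describe the reduction. Given $\nu$, run through all patterns of coincidences in the list that keep $a_1,a_2,0,1,x$ distinct. For each pattern, run through all admissible sets $O$ of vectors with entries in $[-H(\nu),H(\nu)]$ such that every vector of $O$ satisfies the conditions of the system and some vector has $\ord x\ne0$. This yields a finite computable collection of two-dimensional fans $P[O]$. After adding zero coordinates, they all lie in $\RR^{d_0}$ with $d_0=\binom{m_0+1}{2}$. By Proposition \ref{prop:rigid} and the preceding paragraphs:
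\begin{itemize}
\item if $\nu\in K$, one of these fans is $\ST_0(X)$ for an irreducible $X$ over $\overline\QQ$;
\item if $\nu\notin K$, none of them is $\ST_0(X)$ for an irreducible $X$ over any algebraically closed field of characteristic zero.
\end{itemize}
Both statements persist when each fan $P$ is replaced by $P\times\RR^{r-2}\times\{\mathbf 0\}\subset\rd$. For the first, multiply $X$ by a torus. For the second, project to the first factor.

Let $\kk$ have residue characteristic zero. The valuation is trivial on $\overline\QQ\subset\overline\kk$. So if $\nu\in K$, the union of the conjugates of $X$ over $\kk$ is an irreducible variety whose tropical variety is in our collection. Conversely, suppose that a fan $P$ in the collection is $\ST(X)$ with $X$ irreducible over $\kk$. The geometric components $X'$ of $X$ are conjugate, so $\ST(X')=P$. Taking recession fans gives $\ST_0(X')=P$, and therefore $\nu\in K$. Hence an algorithm for question (a) would decide $K$.

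The generic tropical variety of an irreducible variety over $\QQ$ is $\ST_0$ of any of its geometric components. So an algorithm for question (b) would also decide $K$. \qed

\section{Adelic amoebas in algebra}

\subsection{The Bieri--Strebel invariants of curves}

Let $X\subset\GGm^d$ be a variety over $\QQ$, and let $M(X)$ be the quotient of $\ZZ[x_1^{\pm1},\dots,x_d^{\pm1}]$ by the ideal of $X$. The geometric invariant $\Sigma^c_{M(X)}$ of Bieri and Strebel \cite{BS} is a subset of the unit sphere. By \cite[\S4.1]{EKL}, it is the union over all primes $p$ of the radial projections of the sets $\ST_p(X)\smallsetminus\{\mathbf 0\}$. Since Theorem \ref{thm:curves} controls every prime, it determines which invariants come from curves. Call a point of the sphere \textit{rational} if it is the direction of an integer vector.

\begin{corollary}
A subset $\Theta$ of the unit sphere equals $\Sigma^c_{M(X)}$ for a geometrically irreducible curve $X$ over $\QQ$, not contained in a translate of a proper subtorus, if and only if

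\textnormal{(a)} $\Theta$ is a finite union of rational points and of geodesic arcs of length less than $\pi$ with rational endpoints, and

\textnormal{(b)} $\Theta$ lies in no closed hemisphere.
\end{corollary}

\begin{proof}
Necessity follows from Theorem \ref{thm:curves}(b). The directions of the unbounded edges of each $\ST_p(X)$ are rays of $\Sigma$, and these rays positively span $\rd$.

Conversely, by (b) the isolated points of $\Theta$ and the endpoints of its arcs positively span $\rd$. They are therefore the directions of integer vectors $\bw_1,\dots,\bw_n$ with sum zero. Let $\Sigma$ be the corresponding fan. Assign a different prime $p$ to each arc. If the arc joins the directions of $\bw_i$ and $\bw_j$, form $P_p$ from $\Sigma$ by moving these two rays to start at $\bw_i+\bw_j$ and joining that point to the origin. With the evident weights this is a connected tropical curve with recession fan $\Sigma$. Its radial projection lies in $\Theta$ and contains the interior of the arc. Put $P_p=\Sigma$ for all other primes, and apply Theorem \ref{thm:curves}.
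\end{proof}

\end{document}
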